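\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\sE}{\mathcal E}
\newcommand{\sD}{\mathcal D}
\newcommand{\sR}{\mathcal R}
\newcommand{\sF}{\mathcal F}
\newcommand{\opt}{\mathrm{OPT}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{eg}{Example}[section]

\begin{document}
\title{Mimicking fractional servers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
From any online algorithm which serves requests in a metric space with $h$ fractional (or randomised) servers, we construct a deterministic online algorithm with $\lceil (1+\epsilon)h\rceil$ servers whose cost is larger by a factor depending on $\epsilon$ alone. It follows that, when the number of online servers is unrestricted, the deterministic and randomised competitive ratios against an adversary with $h$ servers agree up to a universal constant on every metric space. This rules out the separation asked for by Bienkowski, Byrka, Coester and Je\.z. Together with the recent squared-logarithmic bound for randomised algorithms, it gives a deterministic $O_\epsilon(\log^2 h)$-competitive algorithm for the $(h,k)$-server problem on every metric space whenever $k\geq(1+\epsilon)h$. The previous published bounds were linear in $h$.
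\end{abstract}

\section{The problem}

Requests $r_1,r_2,\ldots$ arrive one at a time at points of a metric space $(M,d)$. A server must be brought to each request before the next is revealed, and the cost is the total distance travelled. A {\em fractional} algorithm with $h$ servers may divide them: it maintains a finitely supported measure of mass $h$, brings unit mass to each request, and pays mass times distance. We ask whether such an algorithm can be mimicked, online and at comparable cost, by a deterministic algorithm whose servers are indivisible but slightly more numerous.

The question has two further readings. A randomised algorithm facing an oblivious adversary may be assumed to move servers only to requests, and its mean configuration is then a fractional algorithm of no greater cost. So we are asking whether extra servers can replace randomness. The question also belongs to the {\em $(h,k)$-server problem}, in which an online algorithm with $k$ servers is compared with the offline optimum $\opt_h$ for $h\leq k$ servers. An algorithm is $c$-competitive if its cost is at most $c\,\opt_h$ plus a constant independent of the requests. Write $\sD_M(h,k)\geq\sR_M(h,k)\geq\sF_M(h,k)$ for the best deterministic, randomised and fractional ratios.

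The $(h,k)$-server problem goes back to Sleator and Tarjan~\cite{ST} and to Manasse et al~\cite{MMS}. On uniform metrics the deterministic ratio is $k/(k-h+1)$ \cite{ST}, and Young~\cite{Young} extended this to weighted stars. Bansal et al~\cite{BEJK} obtained a constant ratio on trees of bounded depth when $k\geq(1+\epsilon)h$. They also showed that two classical algorithms, Double Coverage and the work function algorithm, have ratio $\Omega(h)$ with $2h$ servers. On general metrics the published deterministic bounds known to us are linear in $h$ however large $k$ may be (Koutsoupias and Papadimitriou~\cite{KP}, Koutsoupias~\cite{Kou}).

In the other direction Bienkowski et al~\cite{BBCJ}, following work of Coester et al~\cite{CKL}, found a tree on which $\sR_M(h,k)=\Omega(\log\log h)$ for arbitrarily large $k$. They noted the doubly exponential gap which remained for deterministic algorithms, and asked for a deterministic lower bound substantially larger than the randomised one.

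Much more is known with randomisation. After Bansal et al~\cite{BBMN}, Bubeck et al~\cite{BCLLM} proved $\sR_M(h,h)=O(\log^2h\log|M|)$. A recent preprint of OpenAI~\cite{OAI} gives $O(\log^2h)$ on every metric space, matching the worst-case lower bound of Bubeck et al~\cite{BCR}. Fractional algorithms can be rounded to {\em randomised} ones at constant loss on hierarchically separated trees~\cite{BBMN} and on the line (see Dehghani et al~\cite{DEHLS}), and Coester and Cosson~\cite{CC} show that few random bits are needed on such trees. These roundings reach a general space through an embedding into trees, which loses a factor $\log|M|$. The general derandomisation of Ben-David et al~\cite{BBKTW} applies only to algorithms which are competitive against an adaptive adversary.

We prove three things. The first, Theorem~\ref{thm:main}, is that any fractional algorithm with $h$ servers can be mimicked deterministically with $\lceil(1+\epsilon)h\rceil$ servers, at a loss which depends neither on $h$ nor on $M$. The second is that $\inf_k\sD_M(h,k)\leq C\inf_k\sR_M(h,k)$ with $C$ universal, so that for arbitrarily large $k$ the separation sought in \cite{BBCJ} does not exist. The third is that $\sD_M(h,k)=O_\epsilon(\log^2h)$ for $k\geq(1+\epsilon)h$. Only this last statement uses \cite{OAI}.

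No tree embedding is used. The algorithm leaves every server where it is unless a move pays for itself by lowering a potential. The potential is a transport cost, relaxed by an electrical network which travels with the fractional mass and absorbs rounding errors. Section~\ref{sec:network} constructs the network, Section~\ref{sec:round} gives the algorithm with $O(h)$ servers, and Section~\ref{sec:eps} reduces the number of servers.

Several ingredients have relatives elsewhere. Matching potentials and electrical networks were used for server problems, in a different way, by Coppersmith et al~\cite{CDRS}. Fractional mass is consolidated at centres in the $k$-median rounding of Charikar et al~\cite{CGTS}. Nearest points in random samples of decreasing density appear in Thorup and Zwick~\cite{TZ}. Edges are passed on from overloaded vertices in the spanners of Arya et al~\cite{ADMSS} and the dynamic orientations of Brodal and Fagerberg~\cite{BF}.

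\section{Construction of a moving network}
\label{sec:network}

\subsection{Set-up and examples}

Everything which moves starts at a common point, the origin. Other initial configurations change only the additive constant. All estimates are over an arbitrary finite number of steps, $C$ denotes an absolute constant which may vary from line to line, and subscripts on $C$ show any other dependence.

We describe a moving measure by {\em particles}. These are the points $a$ of an interval carrying Lebesgue measure $\lambda$, and at each time the position of $a$ is a step function of $a$. The {\em length} of the motion is the $\lambda$-integral of the distance travelled. By following optimal couplings between successive measures, a fractional algorithm can be put in this form online, with length equal to its cost. For a finite set $T$ of moving points (which may coincide) the length is the sum of the distances travelled.

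\begin{eg}[Paging]
On a uniform metric, keep a server at a requested point until the fractional mass there falls below $1/(1+\epsilon)$. This needs at most $(1+\epsilon)h$ servers and loses a factor $O(1/\epsilon)$. The extra servers cannot be dispensed with, since $\sD_M(h,h)=h$ when $|M|>h$, whereas $\sR_M(h,h)=O(\log h)$ \cite{ST,FKLMSY}.
\end{eg}

\begin{eg}[A star]
\label{eg:star}
Let each of the $N$ leaves of a star with unit edges hold one server and unit mass, and let the fractional algorithm serve the centre by drawing mass $1/N$ from each leaf. The transport distance between the servers and the mass is now $1$. Moving a server to the centre raises it to $2(1-1/N)$, so this distance will not do as a potential.
\end{eg}

In Example~\ref{eg:star} the difficulty is the deficit left behind by the server. Our aim in this section is a network which can carry such deficits cheaply. It should have small capacity at each point, small resistance between heavy points, and small total change over time. Joining points to their nearest neighbours does not work, because one point may be the nearest neighbour of very many others. The next device deals with this.

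\subsection{Claims and tokens}

Let $T$ be a finite set of moving points. A {\em claim} $\alpha$ has an owner $o(\alpha)\in T$, a weight $\omega(\alpha)>0$, and a {\em token} carried by another point of $T$. Its {\em span} is the distance from owner to token. Its {\em limit} is $\omega(\alpha)$ until it first evicts a token (see below), and $2\omega(\alpha)$ afterwards. The claim {\em expires}, and its token is removed, as soon as the span exceeds the limit.

Three kinds of step may be imposed from outside: the points move, a claim is withdrawn, or a claim is opened with span at most half its weight. Suppose that a token is placed on a point, does not expire, and finds another token there. Then the lighter claim {\em evicts} the token of the heavier, which is placed on the owner of the lighter claim. The same rule then applies at that point.

\begin{ass}
\label{ass:sep}
Distinct weights differ by a factor of at least $64$. Whenever a claim is opened, any two open claims $\alpha\neq\beta$ with $\omega(\beta)\leq\omega(\alpha)$ satisfy $d(o(\alpha),o(\beta))>4\omega(\beta)$.
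\end{ass}

Under this assumption two tokens which meet have different weights, and any token on $o(\alpha)$ during a sequence of evictions belongs to a claim heavier than $\alpha$. So successive evictors have increasing weights, and the sequence ends with at most one token on each point.

\begin{lem}
\label{lem:token}
Suppose Assumption~\ref{ass:sep} holds. Let $L$ be the length of the motion, $\Omega$ the total weight of the claims opened, and $\Omega_0$ the total weight of those which do not expire. Then $\Omega\leq6L+4\Omega_0$, and evictions move tokens a total distance of at most $2\Omega$.
\end{lem}

\begin{proof}
Let $\alpha$ make $n_\alpha$ evictions, and set $E=\sum(n_\alpha-1)^+\omega(\alpha)$. All but at most one of the tokens which $\alpha$ sends to $o(\alpha)$ leave that point while $\alpha$ is open. Such a token leaves because its claim closes or because it is evicted. In the first case that claim, and in the second the evictor, has weight at least $64\,\omega(\alpha)$. Each closure or eviction is counted for at most one $\alpha$, so
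\[ 64E\leq\Omega+\sum n_\alpha\omega(\alpha)\leq2\Omega+E ,\]
and $E\leq\Omega/16$.

An eviction moves a token by the span of the evictor. So evictions move tokens a total distance of at most
\begin{equation}
\label{eq:drift}
\sum_{\alpha:\,n_\alpha\geq1}\omega(\alpha)+2E\leq2\Omega .
\end{equation}
The motion of the points adds at most $2L$ to the spans, since each point owns at most one open claim and carries at most one token. The span of a claim which expires has grown by at least $\omega(\alpha)/2$, and by a further $\omega(\alpha)$ if $n_\alpha\geq1$. This further amount cancels the corresponding term on the left of (\ref{eq:drift}). Hence $(\Omega-\Omega_0)/2\leq2L+\Omega_0+\Omega/8$, and the result follows.
\end{proof}

\subsection{Points which become isolated}

Now give each point of $T$ a {\em level} in $[0,\infty)$, and suppose that each step changes either positions or levels but not both. A point is {\em $R$-low} if its level is at most $R$. Levels are needed only in Section~\ref{ssec:sites}; elsewhere they are all zero.

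\begin{defn}
Let $u\in T$, let $s<t$ be times, and let $R$ be a power of two. Then $(u,s,t,R)$ is a {\em departure} if
\begin{enumerate}
\item[(a)] at time $s$, $u$ is $R$-low and is within $R/1000$ of another $R$-low point;
\item[(b)] in no step between $s$ and $t$ does a point within $R$ of $u$ (including $u$) cease to be $R$-low;
\item[(c)] at time $t$ no other $R$-low point is within $R$ of $u$.
\end{enumerate}
\end{defn}

\begin{lem}
\label{lem:depart}
Consider a finite family of departures such that for each $u$ the intervals $(s,t]$ are disjoint. Then $\sum R\leq CL$, where $L$ is the length of the motion.
\end{lem}

\begin{proof}
Give a departure the weight $\omega=R/100$. Those during which $u$ travels at least $\omega$ contribute at most $100L$, and we discard them. At the cost of a factor $6$ we may suppose that the values of $\log_2R$ are congruent modulo $6$. Embed the finitely many positions isometrically in a normed space, and subdivide the steps linearly so that no point moves more than $\min\omega/10$ in one step. This does not change $L$.

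For each departure let $s'$ be the last time in $[s,t]$ at which some $R$-low point $v\neq u$ is within $\omega/10$ of $u$. At the next time $v$ is still $R$-low, by (b), and is within $\omega/2$ of $u$. At that time open a claim with owner $u$, weight $\omega$ and token on $v$.

By induction on time, an open claim has an $R$-low carrier and its departure has not yet ended. Indeed, the carrier is within $2\omega$ of $u$, and so stays $R$-low by (b). An eviction passes the token to the owner of a lighter open claim, which is $R$-low by (b) for its own departure. By (c) the claim has therefore expired by time $t$.

In the same induction we check Assumption~\ref{ass:sep}. Open claims have distinct owners. If $\omega(\beta)<\omega(\alpha)$ then $o(\beta)$ is low for $\alpha$, so the choice of $s'$ gives $d(o(\alpha),o(\beta))>\omega(\alpha)/10>4\omega(\beta)$. If the weights are equal, the owners are more than $R$ apart when the first of the two departures ends, and so are more than $R-2\omega>4\omega$ apart now. Lemma~\ref{lem:token} applies with $\Omega_0=0$.
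\end{proof}

For $1\leq n<|T|$ let $\Delta_n(u)$ be the distance from $u$ to the $n$th nearest other point of $T$. Put $\Gamma=2^{11}$. We follow $\Delta_n(u)$ by a {\em scale} $\kappa(u)$, initially zero, which is left unchanged as long as
\[ \kappa(u)/\Gamma\leq\Delta_n(u)\leq\Gamma\kappa(u). \]
When this fails, $\kappa(u)$ is reset to zero if $\Delta_n(u)=0$, and otherwise to the power of two in $[\Delta_n(u),2\Delta_n(u))$. An {\em epoch} of $u$ is a maximal period in which its scale is constant and positive.

\begin{cor}
\label{cor:scale}
The sum of $\kappa$ over all epochs of all points is at most $C_nL$.
\end{cor}

\begin{proof}
A downward reset at least halves the scale, so it is enough to sum the new values $2R$ at upward resets. Take such a reset of $u$ at time $t$, and let $s$ be the time of the previous reset, or zero if there was none. At time $s$ there are $n$ other points within $2R/\Gamma\leq R/1000$ of $u$, and at time $t$ there are fewer than $n$ within $R$. Retain each point of $T$ independently with probability $1/2$. With probability at least $2^{-n-1}$, $(u,s,t,R)$ is a departure for the retained set. Apply Lemma~\ref{lem:depart} and take expectations.
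\end{proof}

\subsection{Pointers to near neighbours}

\begin{prop}
\label{prop:pointer}
There is an absolute constant $A$, and an online rule which gives each point $u$ of a moving set $T$ with $|T|\geq2$ a pointer $\pi(u)\in T\setminus\{u\}$, such that
\begin{enumerate}
\item[(i)] $d(u,\pi(u))\leq A\Delta_1(u)$ at all times;
\item[(ii)] each point is the target of at most $A$ pointers;
\item[(iii)] the distances travelled by the positions of the targets $\pi(u)$, including the jumps at changes of target, sum to at most $AL$.
\end{enumerate}
\end{prop}

\begin{proof}
Use the scales with $n=1$ and give $u$ the weight $\omega=2\Gamma\kappa(u)$, so that $\omega/(2\Gamma^2)\leq\Delta_1(u)\leq\omega/2$. Points of scale zero share their position with others, and those at each position point to one another cyclically. Any other point either belongs to a {\em pair}, and points to its partner, or owns a claim of its own weight, and points to the token. We run a separate system of claims for each residue of $\log_2\omega$ modulo $26$.

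After each step, update the scales and dissolve every pair in which a scale has changed or the partners are more than $5\omega$ apart. Then pair off unpaired points of equal positive weight $\omega$ at distance at most $4\omega$, for as long as this is possible. Withdraw the claims of points which have changed scale or been paired. Finally, while some unpaired point of positive scale has no open claim, open one with the token on a nearest neighbour.

Assumption~\ref{ass:sep} holds for equal weights by the pairing, and for unequal weights because $\Delta_1(u)\geq\omega/(2\Gamma^2)$ and $2^{26}>8\Gamma^2$. A pair lasts until the end of an epoch of one partner, or until the partners have travelled a total of $\omega$. By Corollary~\ref{cor:scale} the total weight of all pairs is therefore at most $CL$. A claim which does not expire lasts until the end of an epoch or until its owner is paired, so $\Omega_0\leq CL$. Lemma~\ref{lem:token} gives $\Omega\leq CL$, and in particular the final loop terminates.

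Pointers have length at most $5\omega$, which gives (i), and each point is the target of at most $28$ of them. For (iii), regard the removal of a pointer as a move of its tip back to $u$, and its creation as a move out from $u$. Creations and evictions move the tips by at most $CL$ in all, and by (ii) so does the motion of the points. The total length of the pointers removed is at most the total length created or later gained, which is again at most $CL$.
\end{proof}

\subsection{The network}

Consider particles in an arbitrary metric space $(X,\delta)$, with distribution $\nu_t$ at time $t$ and with motion of length $L$. We describe the network by its energy $\sE_t$, a non-negative quadratic form in the values of a function on the support of $\nu_t$, which is unchanged when a constant is added to the function. Throughout, $\eta=10^{-3}$.

\begin{prop}
\label{prop:network}
For each $\theta\in(0,1/2]$ there is a number $m=m(\theta)\geq4$ and an online choice of such forms $\sE_t$ for which
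\begin{enumerate}
\item[(i)] $|\partial\sE_t(f)/\partial f(x)|\leq\theta\nu_t(x)$ whenever $f$ is $1$-Lipschitz;
\item[(ii)] $\sum_t\sup_f|\sE_t(f)-\sE_{t-1}(f)|\leq CL$, the supremum being over $1$-Lipschitz functions on $X$;
\item[(iii)] if $\nu_t(y)\geq m$ and $\nu_t(z)\geq m$ then $(f(y)-f(z))^2\leq\eta\,\delta(y,z)\,\sE_t(f)$ for every $f$.
\end{enumerate}
\end{prop}

\begin{proof}
For particles $a,b$ at positions $x,x'$ put $q(a,b)=(f(x)-f(x'))^2/\delta(x,x')$, with $0/0=0$. Let $T$ be a Poisson sample of the particles with intensity $\lambda/n$, fixed for all time. Give it the pointers $\pi^T$ of Proposition~\ref{prop:pointer}, breaking ties by the order of the labels; if $|T|<2$ there are no pointers and no contribution below. Define
\[ \sE^{(n)}_t(f)=n\,\E\sum_{a\in T}q(a,\pi^T(a))=\int\E\,q\big(a,\pi^{T\cup\{a\}}(a)\big)\,\lambda(da). \]
The equality is the Mecke formula~\cite[Chapter 4]{LP}. The sample has been averaged out, so the form is deterministic. For a constant $H\geq2$ to be chosen, put $m_i=H^{i+2}$, $m=m_0$ and
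\[ \sE_t=\theta'\sum_{i\geq1}2^{-i}\sE_t^{(m_i)},\qquad\theta'=\frac{\theta}{2+2A}. \]

Let $f$ be $1$-Lipschitz. Each $q$ has partial derivatives in $f$ of size at most $2$, and the expected number of pointers with an end at $x$ is at most $(1+A)\nu_t(x)/n$. This gives (i). Also $q$ is $3$-Lipschitz in each of the two positions, and the motion of $T$ has expected length $L/n$. So (ii) follows from Proposition~\ref{prop:pointer}(iii).

For (iii) we drop $t$ and put $D=\delta(y,z)$ and $B=1+2A$. Let $V_j$ be the closed ball of radius $B^jD$ about $y$. If $V_j$ contains two sample points, then the targets of their pointers lie in $V_{j+1}$. We construct probability measures $\xi_i,\zeta_i\leq2\nu/m_i$ on $V_{2i}$, beginning with the point masses at $y$ and $z$. Given $\xi_i$ and $\zeta_i$, put $n=m_{i+1}$.

Suppose first that $\nu(V_{2i+1})\leq n$. Two sample points in $V_{2i}$ point to each other if there is no further sample point in $V_{2i+1}$. By the bivariate Mecke formula,
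\[ \sE^{(n)}(f)\geq\frac{1}{e\,n}\int_{V_{2i}}\int_{V_{2i}}\frac{(f(x)-f(x'))^2}{2B^{2i}D}\,\nu(dx)\nu(dx'). \]
Since $n/m_i^2=H^{-i-1}$, Jensen's inequality gives
\[ (\xi_i(f)-\zeta_i(f))^2\leq8eB^{2i}H^{-i-1}D\,\sE^{(n)}(f), \]
and we stop.

Suppose instead that $\nu(V_{2i+1})>n$. Then $T$ meets $V_{2i+1}$ with probability at least $1/2$, and we condition on this event. Independently choose a particle $a$ with $\lambda$-density equal to $d\xi_i/d\nu$ at its position. Let $\xi_{i+1}$ be the law of the position of $\pi^{T\cup\{a\}}(a)$. This target lies in $V_{2i+2}$, and it is a point of $T$, so $\xi_{i+1}\leq2\nu/n$. The pointer has length at most $B^{2i+2}D$, whence
\[ (\xi_i(f)-\xi_{i+1}(f))^2\leq4m_i^{-1}B^{2i+2}D\,\sE^{(n)}(f). \]
Construct $\zeta_{i+1}$ in the same way.

The total mass is finite, so the first case eventually occurs. Using $\sE^{(m_j)}\leq2^j\sE/\theta'$ and the triangle inequality,
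\[ |f(y)-f(z)|\leq10\,\big(D\,\sE(f)/\theta'\big)^{1/2}\sum_{j\geq1}(2B^2/H)^{j/2}. \]
This gives (iii) when $H$ is large enough in terms of $\theta$.
\end{proof}

\section{Rounding when the requests are heavy}
\label{sec:round}

Fix $\theta\in(0,1/2]$ and $m=m(\theta)$. In this section particles move in $M$, the motion has length $L$, and requests are made at some of the times.

\begin{ass}
\label{ass:heavy}
When a request is made, the particles at the requested point have mass at least $3m$. There is a request at the origin at time zero.
\end{ass}

\subsection{Gathering the mass at sites}
\label{ssec:sites}

The network has small resistance only between heavy points, so we would like all the mass to be at such points. We gather as much as we can. Each remaining particle is given an allowance $\rho$, which bounds its distance from a heavy point and which will make it cheap to serve from nearby.

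Let $X=M\times[0,\infty)$, with metric $\delta((v,\rho),(v',\rho'))=d(v,v')+30|\rho-\rho'|$. Identify $y\in M$ with $(y,0)$. Given a distribution $\nu_t$ on $X$, call $y\in M$ a {\em site} if $\nu_t(y)\geq m$.

\begin{prop}
\label{prop:sites}
Under Assumption~\ref{ass:heavy} the particles can be given virtual positions in $X$, online and starting at the origin, so that the virtual motion has length at most $CL$ and
\begin{enumerate}
\item[(i)] a particle at a request $r$ has virtual position $(r,0)$, so that $r$ is a site;
\item[(ii)] for every virtual position $(v,\rho)$ there is a site within $\rho$ of $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Each particle has a level, which is zero or a power of two and is initially zero. Some particles belong to {\em groups}. A group has a level $\ell$, shared by its members, and a fixed centre in $M$. At time zero, and after each step of the motion, we do the following.

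First, if there is a request, the particles there are reset to level zero. A member leaves its group if its level has changed or it is more than $3\ell$ from the centre. A group is disbanded if its mass is less than $m$.

Second, choose a power of two $\ell_0$ which is less than every positive level, and less than a tenth of every positive distance among the particles and centres. Take $\ell=0,\ell_0,2\ell_0,4\ell_0,\ldots$ in turn. While some ungrouped particle of level $\ell$ has ungrouped mass at least $2m$ of level $\ell$ within $2\ell$ of it, form a group from mass exactly $2m$ of these, centred at the position of that particle. Then raise to the next level in the list every ungrouped particle of level $\ell$ which has no centre within $5\ell$.

For every power of two $R$ this procedure has the following property.
\begin{quote}
$(*)$ Just before a particle ceases to be $R$-low, the $R$-low mass within $2R$ of it is less than $2m$.
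\end{quote}
Suppose the particle is raised from level $R$, so that it has no centre within $5R$. Every grouped $R$-low particle has a centre within $3R$, and every ungrouped particle of level less than $R$ has one within $5R/2$. So the $R$-low particles within $2R$ are ungrouped and of level $R$, and their mass is less than $2m$. If it is raised from zero to $\ell_0>R$, only particles of level zero at the same point are involved, and the same argument applies. By $(*)$ the procedure terminates, and the particles at a request remain at level zero.

A grouped particle has virtual position $(y,0)$, where $y$ is its centre. An ungrouped particle at $v$ with level $\ell$ has virtual position $(v,5\ell)$. Every centre is a site, so (i) and (ii) hold.

To bound the length, treat each round of changes of level as a separate step. Divide the life of a particle $a$ into excursions, each beginning just after it is reset at a request. Consider an excursion which begins at time $s$ and in which the highest level is $2R>0$. Let $t$ be the first later time at which the $R$-low mass within $R$ of $a$ is less than $2m$. By $(*)$, $t$ falls within the excursion, and no particle within $R$ of $a$ ceases to be $R$-low between $s$ and $t$.

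At time $s$ there is a set of mass at least $3m$, of level zero, at the position of $a$. With probability at least $(1-e^{-1})e^{-2}$, a Poisson sample $T$ of intensity $\lambda/m$ meets this set and avoids the $R$-low particles within $R$ of $a$ at time $t$. In that case $(a,s,t,R)$ is a departure for $T\cup\{a\}$. By Lemma~\ref{lem:depart} and the Mecke formula, the sum of $R$ over the excursions of $a$ has $\lambda$-integral at most $CL$. The levels taken during an excursion add up to at most $4R$. So the integral $U$ of the sum of the successive levels taken by a particle is at most $CL$.

A group of level $\ell$ which is disbanded has lost mass at least $m$, and each particle lost has either given up level $\ell$ or travelled $\ell$ as a member. A group which survives has mass at least $m$ at level $\ell$. Hence the sum of $m\ell$ over all groups is at most $U+L$. Joining or leaving a group changes the virtual position by at most $C\ell$, beyond the distance actually travelled in that step, and each group is formed with mass $2m$. Changes of level contribute at most $CU$. So the virtual length is at most $CL$.
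\end{proof}

From now on $\nu_t$ is the distribution of the virtual positions, and $\sE_t$ is the network which Proposition~\ref{prop:network} associates with them.

\subsection{The potential and its transport plan}

With a view to Section~\ref{sec:eps} we let each particle carry a {\em load} $g(a)\in[1,G]$, a step function such that $\int g\,d\lambda$ is the number of servers. Let $\mu_t\geq\nu_t$ be the distribution of the virtual positions under $g\,d\lambda$. The cost of serving $x=(v,\rho)$ from $s\in M$ is
\[ c(x,s)=\max\Big\{0,\ \frac{d(v,s)-\rho}{4},\ d(v,s)-30\rho\Big\}. \]
This is $1$-Lipschitz in each argument, and equals $d(v,s)$ when $\rho=0$. Also
\begin{equation}
\label{eq:near}
c(x,s)\leq(d(v,s)-\rho)^+\leq d(y,s)\qquad\mbox{if }d(v,y)\leq\rho .
\end{equation}
For a configuration of servers $S=(s_i)$ define
\[ \Phi_t(S)=\sup\Big\{\int f\,d\mu_t-\sum_ip_i-\sE_t(f)\Big\}. \]
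The supremum is over {\em admissible} pairs $(f,p)$, meaning that $f:X\to\R$ is $1$-Lipschitz and $f(x)\leq p_i+c(x,s_i)$ for all $x$ and $i$. The zero pair is admissible, so $\Phi_t\geq0$, and $\Phi_0=0$ at the initial configuration. Until Theorem~\ref{thm:heavy} we fix $t$ and omit it.

\begin{lem}
\label{lem:dual}
The supremum is attained at some $(f,p)$. The measure $w=\mu-\nabla\sE(f)$ satisfies $w\geq\mu-\theta\nu\geq\nu/2$, and is a sum of probability measures $\sigma_i$ such that $f=p_i+c(\cdot,s_i)$ on the support of $\sigma_i$.

Moreover, for any configuration $S'$ and any probability measures $\sigma_i'$ on the support of $\nu$, with sum $w'$,
\begin{align}
\Phi(S')-\Phi(S)\leq{}&\sum_i\int c(\cdot,s_i')\,d\sigma_i'-\sum_i\int c(\cdot,s_i)\,d\sigma_i+\int f\,d(w-w')\nonumber\\
&+\sup_\psi\Big\{\int\psi\,d(w-w')-\sE(\psi)\Big\}.\label{eq:change}
\end{align}
\end{lem}

\begin{proof}
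A pair which satisfies the constraints on the support of $\nu$ extends to $X$: take the minimum of a $1$-Lipschitz extension of $f$ and the functions $p_i+c(\cdot,s_i)$. So the problem is finite-dimensional. The objective is unchanged when a constant is added to $f$ and to every $p_i$, and we may take each $p_i$ minimal, so the supremum is attained by compactness.

The bound on $w$ is Proposition~\ref{prop:network}(i), and $w$ has the same mass as $\mu$. By first order optimality, $(f,p)$ maximises the linear functional $(f',p')\mapsto\int f'\,dw-\sum p_i'$ over admissible pairs. Since $w\geq0$ the Lipschitz constraint does not affect this maximum, for $f'$ may be replaced by $\min_i\{p_i'+c(\cdot,s_i)\}$. Duality for the finite transport problem now gives the $\sigma_i$. Writing $P$ and $P'$ for the costs of the plans $(\sigma_i)$ and $(\sigma_i')$, we get
\[ \Phi(S)=P+\langle f,\nabla\sE(f)\rangle-\sE(f)=P+\sE(f). \]
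If $(f',p')$ is admissible for $S'$ then $\sum p_i'\geq\int f'\,dw'-P'$, so its objective is at most
\[ P'+\int f'\,d(w-w')+\langle f',\nabla\sE(f)\rangle-\sE(f')
=P'+\int f'\,d(w-w')+\sE(f)-\sE(f'-f). \]
Put $\psi=f'-f$.
\end{proof}

\begin{cor}
\label{cor:loan}
Let $y$ be a site. Adding a server at $y$, together with unit mass at $y$ to $\mu$, leaves $\Phi$ unchanged.
\end{cor}

\begin{proof}
If $p_0$ is the variable for the new server, the objective changes by $f(y)-p_0\leq0$. Conversely, let $(f,p)$ be optimal before the addition. Since $w(y)>0$, we have $f(y)=p_i+d(y,s_i)$ for some $i$. Then $f\leq p_i+c(\cdot,s_i)\leq f(y)+c(\cdot,y)$, so $p_0=f(y)$ is admissible.
\end{proof}

\subsection{The algorithm}

Call the move of a server from $s$ to a site $z\neq s$ {\em profitable} if it lowers $\Phi$ by at least $\eta\,d(s,z)$. At each request the algorithm makes profitable moves until none remains. This terminates, since there are finitely many sites.

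The next lemma shows that the request has then been served. The idea is to move a server which supplies the request from a distance, and to provide for the mass which it abandons. Mass with a large allowance takes over the other distant supplies of the request, which it can use more cheaply. Mass with a small allowance is close to a site, and its deficit is passed to the network there.

\begin{lem}
\label{lem:descent}
If there is no profitable move, then each site $r$ holds at least $\mu(r)-\theta\nu(r)-2$ servers.
\end{lem}

\begin{proof}
Suppose not. In the notation of Lemma~\ref{lem:dual}, the servers away from $r$ then contribute more than $2$ to $w(r)$. Let server $1$, at $s$, be nearest to $r$ among those with $s_i\neq r$ and $\sigma_i(r)>0$. Put $D=d(s,r)$ and normalise so that $p_1=0$. Then $f(r)=D$.

At each site $y$ the other servers contribute at least $w(y)-1\geq1$; call these contributions available. At $r$ we count as available only those from servers away from $r$. These also total at least $1$, and they come from distance at least $D$.

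Choose a target site $z$, and a site $y(x)$ for each $x$ in the support of $\sigma_1$. Move server $1$ to $z$ and let $\sigma_1'$ be the point mass at $z$. For each $x$, take an amount $\sigma_1(x)$ of the available contributions at $y(x)$ and reassign it to $x$. Then
\[ \int\psi\,d(w-w')=\int\{\psi(y(x))-\psi(z)\}\,\sigma_1(dx). \]
If every $y(x)$ is within $b$ of $z$, this is at most $(\eta b\,\sE(\psi))^{1/2}$ by Proposition~\ref{prop:network}(iii). So (\ref{eq:change}) gives
\begin{equation}
\label{eq:move}
\Phi(S')-\Phi(S)\leq\int\{\gamma(x)+f(y(x))-f(z)\}\,\sigma_1(dx)+\frac{\eta b}{4},
\end{equation}
where $\gamma(x)$ is any upper bound on $c(x,s')-d(y(x),s')-c(x,s)$ over the positions $s'$ of servers with an available contribution at $y(x)$.

First take every $y(x)$ to be a site $y_0$ nearest to $s$, and put $R=d(s,y_0)\leq D$. We may take $\gamma=R$ and $b=2d(s,z)$, and we have $f(y_0)\leq R$. As the move is not profitable,
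\begin{equation}
\label{eq:flat}
f(z)\leq2R+2\eta\,d(s,z)\qquad\mbox{for every site }z .
\end{equation}
(If $z=s$ this holds because $f(s)\leq0$.) Taking $z=r$ shows that $R\geq D/3$.

Now we make a second choice. Let $x=(v,\rho)$ be in the support of $\sigma_1$, put $\ell=d(v,s)$, and let $y$ be a site within $\rho$ of $v$. Note that $\ell+\rho\geq R\geq D/3$.

If $\ell+2D\leq30\rho$, set $y(x)=r$. An available server is at distance $D'\geq D$ from $r$, and so within $(\ell+2D)+(D'-D)$ of $v$. As a function of distance, $c$ is non-decreasing, with slope at most $1/4$ on $[0,30\rho]$ and at most $1$ beyond. Hence $c(x,s')\leq c(x,s)+D/2+D'-D$, and we may take $\gamma(x)=-D/2$.

If $\ell+2D>30\rho$, set $y(x)=y$. Together with $\ell+\rho\geq D/3$ this inequality gives $\ell>D/4$, and then $\rho<3\ell/10$. Thus $c(x,s)\geq\ell/6\geq D/24$, and by (\ref{eq:near}) we may take $\gamma(x)=-D/24$. We also need to know that $y$ is not far away. Choose $i$ with $\sigma_i(y)>0$. By (\ref{eq:near}) again,
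\[ f(y)=p_i+d(y,s_i)\geq p_i+c(x,s_i)\geq f(x)=c(x,s)\geq\ell/6 .\]
Since $d(s,y)\leq1.3\,\ell$, comparison with (\ref{eq:flat}) gives $\ell\leq13D$, and so $d(s,y)\leq17D$.

Finally let $z$ maximise $f$ over the sites within $17D$ of $s$. These include every $y(x)$, and $z\neq s$ because $R>0$. With $b=34D$, (\ref{eq:move}) gives
\[ \Phi(S')-\Phi(S)\leq-D/24+8.5\,\eta D\leq-17\eta D .\]
This move is profitable, which is a contradiction.
\end{proof}

\begin{thm}
\label{thm:heavy}
Suppose Assumption~\ref{ass:heavy} holds. The algorithm has cost at most $CGL$, and brings to each request at least $\int(g-\theta)\,d\lambda-2$ servers, where the integral is over the particles at the request.

The same is true if, just after a request has been served, we may add or remove servers at that point, while changing the loads of the particles there so that $g$ stays in $[1,G]$ and $\int g\,d\lambda$ remains the number of servers. The servers needed for any such removal are present.
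\end{thm}

\begin{proof}
The number of servers is given by Lemma~\ref{lem:descent} and Proposition~\ref{prop:sites}(i). It exceeds $\int(g-1)\,d\lambda$ because $3m(1-\theta)>2$, which gives the last assertion. Additions and removals do not affect $\nu$ or $\sE$, and by Corollary~\ref{cor:loan} they leave $\Phi$ unchanged.

The set of admissible pairs depends only on $S$. So a step of the particles increases $\Phi$ by at most $G$ times its virtual length, plus $\sup_f|\sE_t(f)-\sE_{t-1}(f)|$. By Propositions~\ref{prop:sites} and \ref{prop:network}(ii) these increases total at most $CGL$. Since $\Phi$ starts at zero and is non-negative, the servers travel at most $\eta^{-1}$ times this amount.
\end{proof}

\section{Extension to $(1+\epsilon)h$ servers}
\label{sec:eps}

Multiplying a fractional algorithm by an integer $K\geq3m$ and taking $g=1$, we already have a deterministic algorithm with $Kh$ servers and constant loss. To reduce the number of servers we use Theorem~\ref{thm:heavy} twice. The first use breaks the mass into pieces of a fixed size. The second maintains a pool, from which servers are lent to clusters containing a bounded number of pieces.

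We need two standard facts about $j$ servers which start at a single point. The first is that the work function algorithm has cost at most $C_j\opt_j$. Indeed, by Koutsoupias and Papadimitriou~\cite{KP} its cost is at most $(2j-1)\opt_j$ plus a multiple, depending only on $j$, of the diameter of the points involved, and this diameter is at most $2\opt_j$. The second is that if a fractional solution with mass $j+\phi$, where $j\geq1$ and $0\leq\phi<1$, has cost $F$, then
\begin{equation}
\label{eq:flow}
\opt_j\leq F/(1-\phi).
\end{equation}
For the solution is a flow in the time-expanded network, with lower bound $1$ at each request. By integrality of flows it is a mixture of integral solutions with $j$ or $j+1$ servers, and the former have total weight $1-\phi$.

\begin{thm}
\label{thm:main}
For each $\epsilon\in(0,1]$ there is a constant $C_\epsilon$ with the following property. Given any metric space and any fractional online algorithm with $h$ servers, there is a deterministic online algorithm with $k=\lceil(1+\epsilon)h\rceil$ servers whose cost on every request sequence is at most $C_\epsilon$ times the fractional cost.
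\end{thm}

\begin{proof}
Let $\theta=\epsilon/5$ and $m=m(\theta)$. Take an integer $K\geq\max\{3m,2/\theta\}$ and put $J=\lceil(1-2\theta)K\rceil$. Apply Theorem~\ref{thm:heavy}, with $g=1$, to $K$ times the fractional algorithm. We obtain $Kh$ moving points, which we call {\em pieces}, with at least $J$ at each request. The length $L'$ of their motion is at most $C_\epsilon$ times the fractional cost.

Let $n=\lceil3mJ/\theta\rceil$. If $Kh\leq n$ then $h$ is bounded in terms of $\epsilon$, and the work function algorithm with $h$ servers suffices by (\ref{eq:flow}). So assume $Kh>n$, and give the pieces the scales $\kappa$ which follow $\Delta_n$. Put $\tau=\Gamma^{-2n-1}/(4n)$. Divide each epoch into {\em stages}, beginning a new stage whenever the piece has travelled more than $\tau\kappa$ since the start of the last. By Corollary~\ref{cor:scale},
\begin{equation}
\label{eq:stages}
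\sum_{\rm stages}\kappa\leq C_\epsilon L' .
\end{equation}

{\em The pool.} All $k$ servers begin in the pool, which is run by Theorem~\ref{thm:heavy}. For this purpose each piece is an interval of particles of mass $\theta/J$, with initial load $g_0=kJ/(\theta Kh)$. Since $(1+\epsilon)(1-2\theta)\geq1+\theta$, we have $1+1/\theta\leq g_0\leq2/\theta$. Any $n$ pieces have mass at least $3m$.

We also maintain disjoint {\em clusters} of pieces. A cluster $Q$ has $\lfloor|Q|/J\rfloor$ servers on loan from the pool, and meanwhile the loads of its members are reduced equally to compensate. The reduction is at most $1/\theta$, so loads remain at least $1$.

Loans are made and repaid at {\em meetings}. To hold a meeting at $y$, we tell the pool that the $n$ pieces nearest to $y$, and all members of the clusters concerned, have moved to $y$, and we give it a request there. Servers being repaid travel to $y$ and are added to the pool, and servers being lent are removed from the pool at $y$. We then tell the pool that the pieces have moved back. These trips play no part in the definition of scales and stages.

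{\em Serving a request.} Once the pieces have moved, we dissolve each cluster which contains a piece whose stage has just ended. Its loan is repaid at a meeting at the position of that piece.

If at least $n$ pieces are at the request $r$, we pass the request to the pool. Otherwise the pieces at $r$ have positive scale, and we select $J$ of them. Unless these already lie in one cluster, we form a new cluster from them and all the clusters which they meet. The old loans are repaid and the new loan is made at a meeting at $r$. Each cluster serves its requests by the work function algorithm, started afresh when the cluster is formed.

{\em Clusters are small.} Say that two members of a cluster are linked if they have occupied the same point at the same time during their current stages. Every cluster is connected by links. Coincident pieces have the same $\Delta_n$, so linked pieces have scales $\kappa,\kappa'$ within a factor $\Gamma^2$, and they are at most $\tau(\kappa+\kappa')$ apart. A connected set of $n+1$ pieces containing $u$ would therefore lie within
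\[ 2n\tau\Gamma^{2n}\kappa(u)<\kappa(u)/\Gamma\leq\Delta_n(u) \]
of $u$, which is impossible. So a cluster has at most $n$ members, and their scales agree up to a factor $\Gamma^{2n}$. The same estimate shows that every point visited by a member in its current stage is within $\kappa(u)$ of any member $u$. This includes the positions of the servers on loan.

{\em The cost.} Let $\kappa$ be the scale of any member of a cluster. At the meeting where the cluster is formed, the pieces and the repaid servers travel at most $C_\epsilon\kappa$. The members, each with mass $1/J$, provide a fractional solution for the requests served by the cluster. So by (\ref{eq:flow}), with $1-\phi\geq1/J$, its work function algorithm costs at most $C_\epsilon$ times the sum of $\kappa$ and the distance travelled by its members during its life. At the meeting where it is dissolved, the distance travelled is at most $C_\epsilon$ times the sum of $\kappa$, the new scale of the piece responsible, and the distance travelled by the members in that step.

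Each formation unites at least two clusters or single pieces. So a cluster which is dissolved, or which survives to the end, results from fewer than $n$ formations, all at comparable scales. We charge their terms $C_\epsilon\kappa$ to the stage whose end caused the dissolution, or to the final stage of any member. By (\ref{eq:stages}), the meetings and the work function algorithms cost at most $C_\epsilon L'$ in all. The motion presented to the pool therefore has length at most $C_\epsilon L'$, and Theorem~\ref{thm:heavy} bounds the cost of the pool.
\end{proof}

\section{Competitive ratios against weak adversaries}

Since the bound in Theorem~\ref{thm:main} holds for each request sequence, it transfers any competitive guarantee.

\begin{cor}
\label{cor:equiv}
For every metric space $M$, all $h\leq k$ and all $\epsilon\in(0,1]$,
\[ \sD_M(h,\lceil(1+\epsilon)k\rceil)\leq C_\epsilon\,\sF_M(h,k)\leq C_\epsilon\,\sR_M(h,k). \]
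In particular, the infima over $k$ of $\sD_M(h,k)$, $\sR_M(h,k)$ and $\sF_M(h,k)$ agree up to a universal constant factor.
\end{cor}

The theorem of \cite{OAI} states that on every metric space there is a randomised algorithm with $h$ servers which is $O(\log^2(h+1))$-competitive against an oblivious adversary with $h$ servers. Taking $k=h$ in Corollary~\ref{cor:equiv}, and leaving any further servers idle, we obtain the following.

\begin{cor}
\label{cor:log}
For every metric space $M$, all $\epsilon\in(0,1]$ and all $k\geq(1+\epsilon)h$,
\[ \sD_M(h,k)\leq C_\epsilon\log^2(h+1). \]
\end{cor}

With \cite{BCLLM} in place of \cite{OAI}, the same argument gives $O_\epsilon(\log^2h\log|M|)$ on finite spaces.

\begin{rem}
We have made no attempt to optimise $C_\epsilon$, and we claim no bound on the running time. Two questions are not settled here. One is the exact order of the worst-case ratio, between the $\Omega(\log\log h)$ of \cite{BBCJ} and Corollary~\ref{cor:log}. For unrestricted $k$ this is now a question about fractional algorithms alone. The other is whether a fractional algorithm on a general metric space can be rounded at constant loss to a randomised algorithm with no extra servers.
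\end{rem}

\begin{thebibliography}{99}

\bibitem{ADMSS} S.~Arya, G.~Das, D.~Mount, J.~Salowe and M.~Smid. Euclidean spanners: short, thin, and lanky. {\em STOC}, 1995.

\bibitem{BBMN} N.~Bansal, N.~Buchbinder, A.~Madry and J.~Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. {\em J. ACM} 62, 2015.

\bibitem{BEJK} N.~Bansal, M.~Eli\'a\v{s}, {\L}.~Je\.z and G.~Koumoutsos. The $(h,k)$-server problem on bounded depth trees. {\em ACM Trans. Algorithms} 15, 2019.

\bibitem{BBKTW} S.~Ben-David, A.~Borodin, R.~Karp, G.~Tardos and A.~Wigderson. On the power of randomization in on-line algorithms. {\em Algorithmica} 11, 1994.

\bibitem{BBCJ} M.~Bienkowski, J.~Byrka, C.~Coester and {\L}.~Je\.z. Unbounded lower bound for $k$-server against weak adversaries. {\em STOC}, 2020. arXiv:1911.01592.

\bibitem{BF} G.~S.~Brodal and R.~Fagerberg. Dynamic representations of sparse graphs. {\em WADS}, 1999.

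\bibitem{BCR} S.~Bubeck, C.~Coester and Y.~Rabani. The randomized $k$-server conjecture is false! {\em STOC}, 2023.

\bibitem{BCLLM} S.~Bubeck, M.~B.~Cohen, J.~R.~Lee, Y.~T.~Lee and A.~Madry. $k$-server via multiscale entropic regularization. {\em STOC}, 2018.

\bibitem{CGTS} M.~Charikar, S.~Guha, \'E.~Tardos and D.~Shmoys. A constant-factor approximation algorithm for the $k$-median problem. {\em J. Comput. System Sci.} 65, 2002.

\bibitem{CC} C.~Coester and R.~Cosson. Randomized $k$-server in polynomial time. arXiv:2605.01497, 2026.

\bibitem{CKL} C.~Coester, E.~Koutsoupias and P.~Lazos. The infinite server problem. {\em ICALP}, 2017.

\bibitem{CDRS} D.~Coppersmith, P.~Doyle, P.~Raghavan and M.~Snir. Random walks on weighted graphs and applications to on-line algorithms. {\em J. ACM} 40, 1993.

\bibitem{DEHLS} S.~Dehghani, S.~Ehsani, M.~Hajiaghayi, V.~Liaghat and S.~Seddighin. Stochastic $k$-server: how should Uber work? {\em ICALP}, 2017.

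\bibitem{FKLMSY} A.~Fiat, R.~Karp, M.~Luby, L.~McGeoch, D.~Sleator and N.~Young. Competitive paging algorithms. {\em J. Algorithms} 12, 1991.

\bibitem{Kou} E.~Koutsoupias. Weak adversaries for the $k$-server problem. {\em FOCS}, 1999.

\bibitem{KP} E.~Koutsoupias and C.~Papadimitriou. On the $k$-server conjecture. {\em J. ACM} 42, 1995.

\bibitem{LP} G.~Last and M.~Penrose. {\em Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{MMS} M.~Manasse, L.~McGeoch and D.~Sleator. Competitive algorithms for server problems. {\em J. Algorithms} 11, 1990.

\bibitem{OAI} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, September 2026.

\bibitem{ST} D.~Sleator and R.~Tarjan. Amortized efficiency of list update and paging rules. {\em Comm. ACM} 28, 1985.

\bibitem{TZ} M.~Thorup and U.~Zwick. Approximate distance oracles. {\em J. ACM} 52, 2005.

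\bibitem{Young} N.~Young. The $k$-server dual and loose competitiveness for paging. {\em Algorithmica} 11, 1994.

\end{thebibliography}

\end{document}
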